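\documentclass[letterpaper,11pt]{article}
\usepackage[hmargin=1in,vmargin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newcommand{\RE}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ST}{\,:\,}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Bounded Cap Overlap and a Quadratic Speedup\\ for Approximate Nearest-Neighbor Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A principal application of polytope approximation is approximate nearest-neighbor searching. Given $n$ points in $\RE^d$, for fixed $d$, the goal is to store them so that a point within a factor $1+\eps$ of the nearest distance can be found quickly. With near-linear storage, the best known query time is $O(\log n + 1/\eps^{(d-1)/2})$, which matches the size of Dudley's approximating polytope. With storage $O(nm)$, the best known tradeoff has an $\eps$-dependent query cost of about $1/(m\,\eps^{d/2})$.

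We reduce this cost to its square root along the entire tradeoff. Up to factors polylogarithmic in $1/\eps$, we obtain storage $O(nm)$ and query time $O(\log n + 1/(\sqrt{m}\,\eps^{d/4}))$ for all $1 \leq m \leq 1/\eps^{d/2}$. In particular, near-linear storage suffices for a query cost of $1/\eps^{d/4}$.

The improvement rests on a geometric theorem. Every piecewise-linear convex function has a lower approximation whose caps have bounded overlap in mean square, regardless of the function and of the error. We prove this by showing that an integral operator built from the function and its Legendre dual is an analytic continuation of the Fourier transform. Queries that lie in few caps are answered by a hierarchical search. The remaining queries occupy little volume, and an area-sensitive approximation bound shows that their answers fit in a small table.
\end{abstract}

%=======================================================================
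\section{Introduction} \label{sec:intro}
%=======================================================================

Much of the recent work on approximating convex bodies by polytopes has been driven by geometric retrieval, and above all by nearest-neighbor searching. Given a set $P$ of $n$ points in $\RE^d$ and a parameter $\eps > 0$, an \emph{$\eps$-approximate nearest neighbor} ($\eps$-ANN) of a query point $q$ is a point of $P$ whose Euclidean distance from $q$ is at most $1+\eps$ times the smallest such distance. We ask how quickly such a point can be found with a given amount of storage. The dimension is fixed, and hidden constants may depend on it. (See Section~\ref{sec:notation} for conventions.)

Solutions are compared by two quantities, the storage $m$ per data point and the term $T$ in a query time of the form $O(\log n + T)$. We ignore factors polylogarithmic in $1/\eps$ in this discussion. Arya, Malamatos, and Mount~\cite{AMM09} achieved the tradeoff $m\,T^2 \approx 1/\eps^{d-1}$. Arya, da Fonseca, and Mount~\cite{AFM17a} used Macbeath regions to achieve $m\,T \approx 1/\eps^{d/2}$. To our knowledge, these are the best bounds known.

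The two tradeoffs essentially agree when storage is near-linear, where both give an exponent of about $d/2$. There is a geometric reason for this. Locally, a query amounts to evaluating a convex function up to error $\eps$, and by Dudley's theorem~\cite{Dud74} about $1/\eps^{d/2}$ affine pieces suffice to represent this function. The pieces can be scanned one at a time, or they can be indexed. The known index has size about $1/\eps^{d/2}$ in the worst case, even when there are far fewer pieces, because it must cover the places where pieces meet. With near-linear storage one is therefore left with scanning.

We show that it is enough to index a small part of the domain. Our main result is the tradeoff $m\,T^2 \approx 1/\eps^{d/2}$.

\begin{thm} \label{thm:main}
Let $P$ be a set of $n$ points in $\RE^d$, let $0 < \eps \leq 1/2$, and let $1 \leq m \leq 1/\eps^{d/2}$. There is a deterministic data structure that answers $\eps$-ANN queries for $P$ with
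\[
    \text{storage}~~ O\!\left( n \Big( m + \log^2 \frac{1}{\eps} \Big) \right)
    \qquad\text{and query time}~~
    O\!\left( \log n + \frac{\log^{9/4} (1/\eps)}{\sqrt{m}\;\eps^{d/4}} \right).
\]
It can be built in time polynomial in $n$ and $1/\eps$.
\end{thm}

With near-linear storage, the exponent in the query time drops from $(d-1)/2$ to $d/4$, which is an improvement for every $d \geq 3$. Previously, a query cost of $1/\eps^{d/4}$ required about $1/\eps^{d/4}$ storage per point. With that much storage, the query cost now becomes $1/\eps^{d/8}$. The old and new tradeoffs meet only at $m = 1/\eps^{d/2}$, where the query time is already polylogarithmic.

We derive Theorem~\ref{thm:main} from a result on convex functions, which also yields new bounds for approximate polytope membership (Section~\ref{sec:membership}).

\begin{thm}[Approximate Evaluation] \label{thm:eval}
Let $f$ be the maximum of $t$ affine functions $\ell_1, \ldots, \ell_t$ on $\RE^k$ whose gradients have norm at most $1$. Let $0 < \eps \leq 1/2$, let $L = \log_2 (1/\eps)$, and let $h \geq 1$. There is a data structure of size
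\[
    O\!\left( t L + \frac{L^{3/2}}{h\,\eps^{k/2}} \right)
\]
that, given a point $x$ of the unit ball, finds in time $O(hL)$ an index $i$ with $\ell_i(x) \geq f(x) - \eps$. It can be built in time polynomial in $t$ and $1/\eps$.
\end{thm}

The source of the saving is the following fact about approximation. It says that the pieces can be chosen so that only a few of them are nearly optimal at a typical point.

\begin{thm}[Bounded Overlap] \label{thm:overlap}
Let $X$ be a convex body in $\RE^k$, let $f$ be the maximum of a finite family of affine functions, and let $\delta > 0$. There is a subfamily whose maximum is at least $f - \delta$ throughout $X$ and that has the following property. If $I(x)$ denotes the number of its members $\ell$ with $\ell(x) \geq f(x) - 5\delta$, then
\[
    \int_X I(x)^2 \, dx ~ \leq ~ c_k \vol(X),
\]
where $c_k$ depends only on $k$.
\end{thm}

The bound does not involve $\delta$, the number of functions, or their slopes. No exponent larger than $2$ works in all dimensions (Section~\ref{sec:sharp}).

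%-----------------------------------------------------------------------
\subsection{Related Work} \label{sec:related}
%-----------------------------------------------------------------------

Arya, Mount, Netanyahu, Silverman, and Wu~\cite{AMN98} achieved linear storage with query time $O(\eps^{-d} \log n)$. The exponent $(d-1)/2$ goes back to Clarkson~\cite{Cla94} and Chan~\cite{Cha98}, and it was combined with near-linear storage in~\cite{AMM09}, building on Har-Peled's approximate Voronoi diagrams~\cite{Har01}. The lower bounds of~\cite{AMM09} apply to a restricted form of these diagrams and do not cover our structure. The connection with polytope membership was developed in~\cite{AFM18,AFM17a}. Later work~\cite{AFM17b,Cha18} gave fast constructions, but to our knowledge it did not improve the relation between storage and query time.

Our starting point is the area-sensitive bound of Arya, da Fonseca, and Mount~\cite{AFM23}. They showed that a convex function with bounded slopes, on a convex domain $A \subset \RE^k$ of width at least $\eps$, can be approximated using $O(\sqrt{\vol(A)}/\eps^{k/2})$ affine pieces. We borrow their functional viewpoint, their polar relation between caps in the primal and the dual, and their use of the Mahler volume. We need a version of their bound for domains that are not convex (Lemma~\ref{lem:area}). Our search hierarchies follow the Macbeath-region hierarchy of~\cite{AFM17a} and its interpretation through the Hilbert metric by Abdelkader and Mount~\cite{AbM18}.

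In the economical cap covering of B\'{a}r\'{a}ny and Larman~\cite{BaL88}, the Macbeath regions are disjoint, but the caps themselves may overlap heavily. Theorem~\ref{thm:overlap} quantifies this overlap. In form it resembles C\'{o}rdoba's estimate for thin rectangles in the plane~\cite{Cor77}. Its proof uses the idea behind Stein's interpolation theorem for analytic families of operators~\cite{Ste56}. Fourier analysis has been applied to volume products by Nazarov~\cite{Naz12} and by Bianchi and Kelly~\cite{BiK15}.

%-----------------------------------------------------------------------
\subsection{Notation and Background} \label{sec:notation}
%-----------------------------------------------------------------------

We work on a real RAM with the floor function and integer logarithms, as is customary for grid-based methods, and we measure storage in words. A \emph{convex body} is a compact convex set with nonempty interior. We write $\vol$ for Lebesgue measure, $B$ for the Euclidean unit ball, and $\|\cdot\|_2$ for the $L^2$ norm of a function. The polar of a set $S$ is $S^{\circ} = \{v \ST \inner{v}{p} \leq 1 \text{ for all } p \in S\}$. The conjugate of a convex function $F$ is $F^*(p) = \sup_x (\inner{x}{p} - F(x))$. If $F$ is proper and lower semicontinuous, then $F^{**} = F$~\cite{Roc97}.

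Besides Plancherel's theorem, we use three known results. The first combines the lower bound on the Mahler volume (see, e.g.,~\cite{Kup08}) with the Rogers--Shephard inequality $\vol(S-S) \leq \binom{2k}{k} \vol(S)$~\cite{RoS57}.

\begin{lem} \label{lem:mahler}
Every convex body $S \subset \RE^k$ satisfies $\vol(S) \cdot \vol((S-S)^{\circ}) = \Omega(1)$.
\end{lem}

\begin{lem}[Phragm\'{e}n--Lindel\"{o}f; see~\cite{Tit39}] \label{lem:pl}
Suppose that an entire function grows at most polynomially in the halfplane $\operatorname{Re} z \geq 0$ and has modulus at most $M$ on the imaginary axis. Then it has modulus at most $M$ throughout this halfplane.
\end{lem}

\begin{lem}[Arya et al.~\cite{AMN98}] \label{lem:crude}
A set of $n$ points in $\RE^d$ can be stored in $O(n)$ space, in polynomial time, so that a point within twice the nearest distance from a query can be found in $O(\log n)$ time.
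\end{lem}

%-----------------------------------------------------------------------
\subsection{Overview of Methods}
%-----------------------------------------------------------------------

Consider the problem of Theorem~\ref{thm:eval}. At each scale $\delta = 1, 1/2, 1/4, \ldots$, down to about $\eps$, we select pieces that approximate $f$ to within $\delta$. Each selected piece is linked to a constant number of pieces at the next scale. This hierarchy stores only pieces, so its size is $O(tL)$. A query descends it while keeping a list of the pieces that are still nearly optimal. If the list never has more than $h$ entries, the query takes $O(hL)$ time. Otherwise we call the query \emph{heavy}.

By Theorem~\ref{thm:overlap}, the heavy queries are confined to a set of volume about $1/h^2$. An area-sensitive bound charges for the square root of this volume. The answers to all heavy queries can therefore be indexed in about $1/(h\,\eps^{k/2})$ space. In the nearest-neighbor application, a table is needed only for functions with more than $h$ pieces, and there are about $n/h$ of these. This accounts for the second factor of $h$ in the tradeoff.

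To prove Theorem~\ref{thm:overlap}, we study the gap $D(x,p) = F(x) + F^*(p) - \inner{x}{p}$ in the Fenchel--Young inequality. The kernel $e^{-D/\delta}$ is a smooth substitute for the relation ``$x$ lies in the cap of $p$.'' When $1/\delta$ is replaced by an imaginary number, it becomes the Fourier kernel multiplied by phases. Because $D \geq 0$, the operator norm of the Fourier transform carries over to real $\delta$. Both the overlap bound and the area-sensitive bound follow from this one inequality.

\bigskip

Section~\ref{sec:reduction} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:eval}. Section~\ref{sec:caps} develops the geometry and proves Theorem~\ref{thm:overlap}. Section~\ref{sec:structure} presents the data structure of Theorem~\ref{thm:eval}, and Section~\ref{sec:additional} contains two further results.

%=======================================================================
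\section{From Nearest Neighbors to Convex Functions} \label{sec:reduction}
%=======================================================================

Reductions of the following kind appear in~\cite{AMM09,AFM18}. We include a short version that suits our needs.

\begin{lem} \label{lem:reduction}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:eval}.
\end{lem}

\begin{proof}
Let $L = \log_2(1/\eps)$. Order $P$ by starting at any point and repeatedly appending a point farthest from those already listed. Let $r(p)$ be the distance from $p$ to the nearest earlier point, with $r(p) = \infty$ for the first. These values are nonincreasing. Hence every point of $P$ is within distance $\sigma$ of the prefix $P_{\sigma} = \{p \ST r(p) > \sigma\}$.

For each integer power of two $s$, consider a grid of cubes of diameter $s$. For a cube $Q$ of this grid with center $z$, let
\[
    R(Q) ~ = ~ P_{\eps s/4} \cap (z + 5 s B).
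\]
We store $Q$ in a balanced search tree if $|R(Q)| \geq 2$. In such a cube, every $p \in R(Q)$ other than the earliest satisfies $\eps s/4 < r(p) \leq 10 s$. A given point satisfies this for $O(L)$ values of $s$, and for each of them it belongs to $R(Q)$ for $O(1)$ cubes. Thus, the sets $R(Q)$ of the stored cubes have total size $O(nL)$.

For a stored cube, write $\widetilde{p} = (p - z)/(5s)$, and associate with each $p \in R(Q)$ the affine function
\[
    \ell_p(x) ~ = ~ \inner{\widetilde{p}}{x} - \tfrac{1}{2}\|\widetilde{p}\|^2
        ~ = ~ \tfrac{1}{2}\big( \|x\|^2 - \|x - \widetilde{p}\|^2 \big).
\]
Its gradient has norm at most $1$. Set $h = \lceil L^{5/4}/(\sqrt{m}\,\eps^{d/4}) \rceil$. If $|R(Q)| \leq h$, we keep these functions in a list. Otherwise, we apply Theorem~\ref{thm:eval} to them with $k = d$ and error $\eps/50$. The second case occurs for $O(nL/h)$ cubes. The total storage, including the structure of Lemma~\ref{lem:crude}, is
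\[
    O\!\left( n L^2 + \frac{nL}{h} \cdot \frac{L^{3/2}}{h\,\eps^{d/2}} \right) ~ = ~ O(nL^2 + nm).
\]

Given a query $q$, let $a^*$ be its nearest neighbor and $r^* = \|q - a^*\|$. Use Lemma~\ref{lem:crude} to find $a \in P$ with $r := \|q - a\| \leq 2r^*$. If $r = 0$, return $a$. Otherwise, take the power of two $s$ with $2s \leq r < 4s$, so that $s \leq r^*$, and look up the cube $Q$ of diameter $s$ containing $q$. Each of $a$ and $a^*$ is within $\eps s/4$ of a point of $P_{\eps s/4}$, and these two points belong to $R(Q)$.

If $Q$ is not stored, the two points coincide. Then $\|a - a^*\| \leq \eps s/2$, and we return $a$. If $Q$ is stored, we find $p \in R(Q)$ that maximizes $\ell_p$ at $x = (q - z)/(5s)$ up to an error of $\eps/50$. This error contributes at most $\eps s^2$ to the squared distance, and so
\[
    \|q - p\|^2 ~ \leq ~ \left( r^* + \frac{\eps s}{4} \right)^{2} + \eps s^2 ~ \leq ~ \big( (1+\eps)\, r^* \big)^2.
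\]
The query time is $O(\log n + hL)$, as claimed. All of the preprocessing takes polynomial time.
\end{proof}

%=======================================================================
\section{Caps and Their Overlap} \label{sec:caps}
%=======================================================================

Throughout this section, $X \subset \RE^k$ is a convex body and $f$ is the maximum of finitely many affine functions $\ell_i(x) = \inner{p_i}{x} - b_i$. Let $F$ equal $f$ on $X$ and $+\infty$ elsewhere. Its conjugate $F^*$ is finite and continuous on $\RE^k$. For $x \in X$ and $p \in \RE^k$, define the \emph{gap}
\[
    D(x,p) ~ = ~ F(x) + F^*(p) - \inner{x}{p} ~ \geq ~ 0.
\]
We discard duplicates, as well as any $\ell_i$ that is nowhere equal to $f$ on $X$. Each remaining piece satisfies $F^*(p_i) = b_i$. It is therefore determined by its \emph{slope} $p_i$, and
\[
    D(x,p_i) ~ = ~ f(x) - \ell_i(x) \qquad \text{for all $x \in X$}.
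\]

%-----------------------------------------------------------------------
\subsection{Basic Concepts} \label{sec:basics}
%-----------------------------------------------------------------------

The definitions and lemmas of this subsection use only the fact that $F$ and $F^*$ are conjugates of each other. They remain valid when the two functions exchange roles, and we mark the resulting objects with a star.

For $\delta > 0$ and $x \in \dom F$, define the \emph{cap} and the \emph{window} of $x$ by
\[
    C_{\delta}(x) ~ = ~ \{ p \in \dom F^* \ST D(x,p) \leq \delta \}
    \qquad\text{and}\qquad
    W_{\delta}(x) ~ = ~ \delta \big( C_{\delta}(x) - C_{\delta}(x) \big)^{\circ}.
\]
The cap is the projection of what~\cite{AFM23} calls a cap in the dual. The window is a symmetric counterpart of its polar, and it plays the role of a Macbeath region. We call $x$ \emph{regular} if $C_{\delta}(x)$ is a convex body for every $\delta > 0$. The window is then a convex body that is symmetric about the origin. On the dual side every $p \in \RE^k$ is regular, since $C^*_{\delta}(p) = \{x \in X \ST D(x,p) \leq \delta\}$ and $f$ is continuous on $X$.

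Since $F^{**} = F$, the infimum of $D(x,\cdot)$ is zero. If $x$ is regular, it is attained at some point $p_0$. By the convexity of $D(x,\cdot)$,
\begin{equation} \label{eq:scaling}
    C_{\lambda\delta}(x) ~ \subseteq ~ p_0 + \lambda \big( C_{\delta}(x) - p_0 \big) \qquad \text{for all $\lambda \geq 1$}.
\end{equation}

We regard two points as close if they see nearly the same gaps. Let $G_{\delta} = D + \delta$, and for $x, y \in \dom F$ define
\[
    \rho_{\delta}(x,y) ~ = ~ \sup_{p \in \dom F^*} \left| \ln \frac{G_{\delta}(x,p)}{G_{\delta}(y,p)} \right|.
\]
This variant of the Hilbert metric is symmetric and obeys the triangle inequality. Directly from the definition,
\begin{equation} \label{eq:scales}
    \rho_{\delta} ~ \leq ~ \rho_{\delta/2} ~ \leq ~ \rho_{\delta} + \ln 2.
\end{equation}
Our first lemma states that its small balls are comparable to windows.

\begin{lem} \label{lem:window}
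Let $x$ be regular, and let $W = W_{\delta}(x)$.
\begin{enumerate}
\item[$(i)$] If $0 \leq \sigma \leq 1/4$ and $y \in x + \sigma W$, then $y \in \dom F$ and $\rho_{\delta}(x,y) \leq 4\sigma$.
\item[$(ii)$] If $y \in \dom F$ and $\rho_{\delta}(x,y) \leq r$, then $y \in x + 4(e^r - 1) W$.
\end{enumerate}
\end{lem}

\begin{proof}
For~(i), write $y = x + \sigma v$ with $v \in W$. By Eq.~\eqref{eq:scaling} and the definition of $W$, every $p \in \dom F^*$ satisfies $|\inner{v}{p - p_0}| \leq \max(\delta, D(x,p))$. From $F = F^{**}$ we obtain
\[
    F(y) - F(x) - \sigma \inner{v}{p_0}
        ~ = ~ \sup_{p} \big( \sigma \inner{v}{p - p_0} - D(x,p) \big)
        ~ \in ~ [0, \sigma\delta].
\]
In particular, $F(y)$ is finite. The difference $G_{\delta}(y,p) - G_{\delta}(x,p)$ equals this quantity minus $\sigma \inner{v}{p - p_0}$. Its absolute value is thus at most $2\sigma\, G_{\delta}(x,p)$. It follows that $\rho_{\delta}(x,y) \leq -\ln(1 - 2\sigma) \leq 4\sigma$.

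For~(ii), let $p \in C_{\delta}(x)$, so that $G_{\delta}(x,p) \leq 2\delta$. Then
\[
    \big| F(y) - F(x) - \inner{y - x}{p} \big| ~ = ~ \big| G_{\delta}(y,p) - G_{\delta}(x,p) \big| ~ \leq ~ 2 (e^r - 1) \delta.
\]
Applying this to two points $p, p'$ of the cap gives $\inner{y - x}{p - p'} \leq 4(e^r - 1)\delta$.
\end{proof}

Fix $\eta = 1/(64k)$. A set of regular points is \emph{$\delta$-separated} if $\rho_{\delta}(x,y) > \eta$ for any two of them. The \emph{cell} of a regular point $x$ is
\[
    U_{\delta}(x) ~ = ~ x + \frac{\eta}{12}\, W_{\delta}(x).
\]

\begin{lem} \label{lem:cells}
Let $x$ be regular.
\begin{enumerate}
\item[$(i)$] $\vol(U_{\delta}(x)) \cdot \vol(C_{\delta}(x)) = \Omega(\delta^k)$.
\item[$(ii)$] If $y \in U_{\delta}(x)$, then $y \in \dom F$ and $D(y,p) \leq 2 D(x,p) + \delta$ for all $p \in \dom F^*$.
\item[$(iii)$] The points of a $\delta$-separated set have pairwise disjoint cells.
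\item[$(iv)$] For any constant $r$, a $\delta$-separated set has $O(1)$ points $y$ with $\rho_{\delta}(x,y) \leq r$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim~(i) is Lemma~\ref{lem:mahler}. By Lemma~\ref{lem:window}(i), every point of $U_{\delta}(x)$ is within distance $\eta/3 < \ln 2$ of $x$. This gives~(ii), and with the triangle inequality it gives~(iii).

For~(iv), let $W = W_{\delta}(x)$ and $\lambda = 2e^r$. If $\rho_{\delta}(x,y) \leq r$, then $C_{\delta}(y) \subseteq C_{\lambda\delta}(x)$, and so Eq.~\eqref{eq:scaling} yields $W_{\delta}(y) \supseteq W/\lambda$. By~(iii), the bodies $y + \frac{\eta}{12\lambda} W$ are pairwise disjoint. By Lemma~\ref{lem:window}(ii), they lie in $x + (4e^r + 1) W$. Comparing volumes completes the proof.
\end{proof}

%-----------------------------------------------------------------------
\subsection{The Gap as an Integral Kernel} \label{sec:kernel}
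%-----------------------------------------------------------------------

The next lemma is our only analytic tool. The sole property of the conjugate pair that matters in it is that $D \geq 0$.

\begin{lem} \label{lem:kernel}
Let $\varphi$ be a bounded measurable real function on $X$, and let $\psi$ be a bounded measurable real function on $\RE^k$ with bounded support. For every $\delta > 0$,
\[
    \left| \iint e^{-D(x,p)/\delta}\, \varphi(x)\, \psi(p) \, dx \, dp \right|
        ~ \leq ~ (2\pi\delta)^{k/2}\, \|\varphi\|_2\, \|\psi\|_2.
\]
\end{lem}

\begin{proof}
For complex $z$, define
\[
    g(z) ~ = ~ \iint e^{-z D(x,p)}\, \varphi(x)\, \psi(p) \, dx \, dp.
\]
The domain of integration is bounded and $D$ is bounded on it, so $g$ is entire. Because $D \geq 0$, the function $g$ is bounded in the halfplane $\operatorname{Re} z \geq 0$. For real $\tau \neq 0$,
\[
    g(i\tau) ~ = ~ \iint e^{i\tau \inner{x}{p}} \left( e^{-i\tau F(x)} \varphi(x) \right) \left( e^{-i\tau F^*(p)} \psi(p) \right) dx \, dp.
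\]
The two factors in parentheses have the same $L^2$ norms as $\varphi$ and $\psi$. By Plancherel's theorem and the Cauchy--Schwarz inequality, $|g(i\tau)| \leq (2\pi/|\tau|)^{k/2} \|\varphi\|_2 \|\psi\|_2$.

Thus, the entire function $z^k g(z)^2$ has modulus at most $(2\pi)^k \|\varphi\|_2^2 \|\psi\|_2^2$ on the imaginary axis, and it is $O(|z|^k)$ in the right halfplane. By Lemma~\ref{lem:pl}, the bound on the axis also holds at $z = 1/\delta$. This is the assertion.
\end{proof}

%-----------------------------------------------------------------------
\subsection{Bounding the Overlap} \label{sec:overlap}
%-----------------------------------------------------------------------

We apply Lemma~\ref{lem:kernel} twice. The first application bounds the sum of the reciprocal volumes of the cells of a set of slopes. The second converts this into a bound on overlap.

\begin{lem} \label{lem:overlap}
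Let $N \subset \RE^k$ be a finite set that is $\delta$-separated with respect to $\rho^*_{\delta}$. For $x \in X$, let $I(x)$ be the number of $p \in N$ with $D(x,p) \leq 5\delta$. Then $\int_X I(x)^2 \, dx = O(\vol(X))$.
\end{lem}

\begin{proof}
Write $U_p = U^*_{\delta}(p)$ and $u_p = \vol(U_p)$. The cells $U_p$, for $p \in N$, are pairwise disjoint. Let $U$ be their union, and define
\[
    Z(p') ~ = ~ \int_X e^{-D(x,p')/\delta} \, dx.
\]
Lemma~\ref{lem:kernel}, with $\varphi = 1$ and $\psi$ equal to $Z$ on $U$ and zero elsewhere, gives $\int_U Z^2 \leq (2\pi\delta)^k \vol(X)$. If $p' \in U_p$ and $x \in C^*_{\delta}(p)$, then $D(x,p') \leq 3\delta$ by Lemma~\ref{lem:cells}(ii). So, by Lemma~\ref{lem:cells}(i), throughout $U_p$ we have
\[
    Z ~ \geq ~ e^{-3} \vol(C^*_{\delta}(p)) ~ = ~ \Omega(\delta^k / u_p).
\]
Hence $\int_U Z^2 = \Omega\big( \delta^{2k} \sum_p 1/u_p \big)$, and we conclude that
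\begin{equation} \label{eq:reciprocal}
    \sum_{p \in N} \frac{1}{u_p} ~ = ~ O\!\left( \frac{\vol(X)}{\delta^k} \right).
\end{equation}

Now let $\psi$ equal $1/u_p$ on each $U_p$ and zero elsewhere. The left side of Eq.~\eqref{eq:reciprocal} is $\|\psi\|_2^2$. If $D(x,p) \leq 5\delta$, then $D(x,p') \leq 11\delta$ for all $p' \in U_p$. Therefore,
\[
    \int e^{-D(x,p')/\delta}\, \psi(p') \, dp' ~ \geq ~ e^{-11} I(x).
\]
Lemma~\ref{lem:kernel} with $\varphi = I$ yields $e^{-11} \|I\|_2^2 \leq (2\pi\delta)^{k/2} \|I\|_2 \|\psi\|_2$. By Eq.~\eqref{eq:reciprocal}, $\|I\|_2^2 = O(\vol(X))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
Take the pieces whose slopes form a maximal $\delta$-separated subset $N$ of all the slopes. Given $x \in X$, there is a slope $p_i$ with $D(x,p_i) = 0$, and there is $p \in N$ with $\rho^*_{\delta}(p_i,p) \leq \eta$. Then $D(x,p) \leq (e^{\eta} - 1)\delta \leq \delta$. The chosen pieces therefore approximate $f$ as required, and Lemma~\ref{lem:overlap} bounds their overlap.
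\end{proof}

%-----------------------------------------------------------------------
\subsection{An Area-Sensitive Packing Bound} \label{sec:area}
%-----------------------------------------------------------------------

The same inequality gives a counterpart of the functional bound of~\cite{AFM23} in which the domain is an arbitrary measurable set. We need this generality because the heavy queries may be scattered throughout $X$.

\begin{lem} \label{lem:area}
Let $A \subseteq X$ and $S \subset \RE^k$ be bounded measurable sets. Let $M \subset X$ be a finite $\delta$-separated set such that $U_{\delta}(x) \subseteq A$ and $C_{\delta}(x) \subseteq S$ for all $x \in M$. Then
\[
    |M| ~ = ~ O\!\left( \frac{\sqrt{\vol(A) \vol(S)}}{\delta^{k/2}} \right).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cells}, the products $U_{\delta}(x) \times C_{\delta}(x)$, for $x \in M$, are pairwise disjoint subsets of $A \times S$. Each has volume $\Omega(\delta^k)$, and $D \leq 3\delta$ on each. Hence the integral of $e^{-D/\delta}$ over $A \times S$ is $\Omega(|M|\, \delta^k)$. By Lemma~\ref{lem:kernel}, applied to the indicator functions of $A$ and $S$, it is at most $(2\pi\delta)^{k/2} \sqrt{\vol(A) \vol(S)}$.
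\end{proof}

%=======================================================================
\section{Searching and Tabulating} \label{sec:structure}
%=======================================================================

We now prove Theorem~\ref{thm:eval}. We apply Section~\ref{sec:caps} with $X = [-2,2]^k$. Let $\delta_0$ be the largest power of two that is at most $\eps/2$. The \emph{scales} are the $O(L)$ numbers $1, 1/2, \ldots, \delta_0$.

Let $\Gamma$ be the set of points of $B$ whose coordinates are integer multiples of $\eps/(4\sqrt{k})$. Rounding the coordinates of a query toward zero moves it to a point of $\Gamma$ at distance at most $\eps/4$. This changes each difference $f - \ell_i$ by at most $\eps/2$. It therefore suffices to find, for a query $x \in \Gamma$, a slope $p_i$ with $D(x,p_i) \leq \delta_0$.

Consider any $x \in B$ and $p \neq 0$. The point $y = x + p/\|p\|$ lies in $X$, and $f(y) \leq f(x) + 1$. From $F^*(p) \geq \inner{y}{p} - f(y)$ we obtain $D(x,p) \geq \|p\| - 1$. Since $F^*$ is continuous, it follows that $x$ is regular and that
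\begin{equation} \label{eq:bounded}
    C_{\delta}(x) ~ \subseteq ~ 2B \qquad \text{for all $x \in B$ and $\delta \leq 1$}.
\end{equation}

%-----------------------------------------------------------------------
\subsection{Linked Nets} \label{sec:nets}
%-----------------------------------------------------------------------

Both parts of the data structure are hierarchies of the same kind. Let $Y$ be a finite set of regular points, on either the primal or the dual side. For each scale $\delta$, let $Y_{\delta}$ be a maximal $\delta$-separated subset of $Y$. Every $y \in Y$ has a \emph{representative} in $Y_{\delta}$, that is, a point within $\rho_{\delta}$-distance $\eta$ of $y$. Fix one for each scale.

For $\delta > \delta_0$, the \emph{children} of a node $c \in Y_{\delta}$ are the nodes $c' \in Y_{\delta/2}$ with $\rho_{\delta}(c,c') \leq 1$. By Eq.~\eqref{eq:scales} and Lemma~\ref{lem:cells}(iv), each node has $O(1)$ children. The hierarchy thus takes $O(\sum_{\delta} |Y_{\delta}|)$ space. By Eq.~\eqref{eq:scales} and the triangle inequality, we also have the following.

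\begin{lem} \label{lem:descent}
If $y \in Y$, $\delta > \delta_0$, and $c \in Y_{\delta}$ satisfies $\rho_{\delta}(y,c) \leq 1/2$, then the representative of $y$ in $Y_{\delta/2}$ is a child of $c$.
\end{lem}

%-----------------------------------------------------------------------
\subsection{Light Queries} \label{sec:light}
%-----------------------------------------------------------------------

Build this hierarchy on the set of slopes, using $\rho^*_{\delta}$, and denote its levels by $N_{\delta}$. Its size is $O(tL)$. Every slope has a gap of $O(1)$ throughout $X$, so any two slopes are at $\rho^*_1$-distance $O(1)$. By Lemma~\ref{lem:cells}(iv), $|N_1| = O(1)$.

Given $x \in \Gamma$, we process the scales in decreasing order. The \emph{candidates} at scale $1$ are the nodes of $N_1$. At scale $\delta$, we proceed as follows.
\begin{enumerate}
\item Evaluate the pieces of all candidates at $x$, and let $v$ be the largest value.
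\item Keep the candidates whose value is at least $v - \delta$. If more than $h$ are kept, stop and declare $x$ to be \emph{heavy}.
\item If $\delta = \delta_0$, return a candidate of value $v$. Otherwise, the candidates at scale $\delta/2$ are the children of the kept nodes, with duplicates removed by marking.
\end{enumerate}

\begin{lem} \label{lem:light}
The search takes $O(hL)$ time. If it returns a slope $p$, then $D(x,p) \leq \delta_0$. If it declares $x$ heavy, then for some scale $\delta$ there are more than $h$ slopes $p \in N_{\delta}$ with $D(x,p) \leq 2\delta$.
\end{lem}

\begin{proof}
There are $O(h)$ candidates at each scale, which gives the running time. Let $p_i$ be a slope with $D(x,p_i) = 0$. Its representative in $N_{\delta}$ has gap at most $(e^{\eta} - 1)\delta \leq \delta$ at $x$. If this representative is a candidate, then its value is at least $f(x) - \delta \geq v - \delta$, and so it is kept. By Lemma~\ref{lem:descent}, the next representative is then a candidate as well.

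By induction, the representative of $p_i$ is a candidate at every scale that the search reaches, and so $v \geq f(x) - \delta$ at each of them. At the last scale this proves that the answer is correct. At every scale it shows that the kept slopes have gap at most $2\delta$.
\end{proof}

%-----------------------------------------------------------------------
\subsection{Heavy Queries} \label{sec:heavy}
%-----------------------------------------------------------------------

Let $H \subseteq \Gamma$ be the set of heavy points. Build the hierarchy of Section~\ref{sec:nets} on $H$, using $\rho_{\delta}$, and denote its levels by $H_{\delta}$. The next lemma brings the two bounds of Section~\ref{sec:caps} together.

\begin{lem} \label{lem:heavy-size}
For every scale $\delta$, $|H_{\delta}| = O\big( \sqrt{L} / (h\, \eps^{k/2}) \big)$. Also, $|H_1| = O(1)$.
\end{lem}

\begin{proof}
For each scale $\delta$ and $y \in X$, let $I_{\delta}(y)$ be the number of $p \in N_{\delta}$ with $D(y,p) \leq 5\delta$. Let $A$ be the set of $y \in X$ such that $I_{\delta}(y) > h$ for some scale $\delta$. Lemma~\ref{lem:overlap} and Markov's inequality give
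\[
    \vol(A) ~ \leq ~ \sum_{\delta} \frac{1}{h^2} \int_X I_{\delta}(y)^2 \, dy ~ = ~ O\!\left( \frac{L}{h^2} \right).
\]

We claim that $U_{\delta_0}(x) \subseteq A$ for every $x \in H$. By Lemma~\ref{lem:light}, for some scale $\delta$ there are more than $h$ slopes $p \in N_{\delta}$ with $D(x,p) \leq 2\delta$. By Lemma~\ref{lem:cells}(ii), each $y \in U_{\delta_0}(x)$ lies in $X$ and satisfies $D(y,p) \leq 4\delta + \delta_0 \leq 5\delta$ for all of these slopes. Thus $y \in A$.

By Eq.~\eqref{eq:scales}, every level of the hierarchy is $\delta_0$-separated. In view of Eq.~\eqref{eq:bounded}, we may apply Lemma~\ref{lem:area} to it at scale $\delta_0$, with this set $A$ and with $S = 2B$. This gives the first bound. The second follows from Lemma~\ref{lem:area} at scale $1$ with $A = X$.
\end{proof}

To navigate this hierarchy, we need a constant-time substitute for the distance $\rho_{\delta}$. For a node $c \in H_{\delta}$, the window $W = W_{\delta}(c)$ is a polytope that is symmetric about the origin. Choose vertices $v_1, \ldots, v_k$ of $W$ that maximize $|\det(v_1, \ldots, v_k)|$, and let $\Pi = \{ \sum_j a_j v_j \ST |a_j| \leq 1/k \}$. By convexity $\Pi \subseteq W$, and by Cramer's rule $W \subseteq k\Pi$. We store with $c$ the parallelepiped $c + \Pi/8$, called its \emph{box}. Since $4(e^{\eta} - 1)k \leq 8\eta k = 1/8$, Lemma~\ref{lem:window} implies that, for $x \in X$,
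\begin{equation} \label{eq:box}
    \rho_{\delta}(x,c) \leq \eta
        \quad\Longrightarrow\quad x \in c + \Pi/8
        \quad\Longrightarrow\quad \rho_{\delta}(x,c) \leq 1/2.
\end{equation}
With each node $c \in H_{\delta_0}$ we also store a slope $p_i$ such that $D(c,p_i) = 0$.

\begin{lem} \label{lem:heavy-query}
Given $x \in H$, a slope $p_i$ with $D(x,p_i) \leq \delta_0$ can be found in $O(L)$ time.
\end{lem}

\begin{proof}
Start at a node of $H_1$ whose box contains $x$, and repeatedly move to any child whose box contains $x$. By the first implication in Eq.~\eqref{eq:box}, the box of every representative of $x$ contains $x$, so a starting node exists. By the second implication and Lemma~\ref{lem:descent}, the next representative of $x$ is always a child of the current node, so the descent can always continue. Each step takes $O(1)$ time.

The final node $c$ satisfies $\rho_{\delta_0}(x,c) \leq 1/2$. Its stored slope has $G_{\delta_0}(c,p_i) = \delta_0$, and hence $D(x,p_i) \leq (e^{1/2} - 1)\delta_0 \leq \delta_0$.
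\end{proof}

%-----------------------------------------------------------------------
\subsection{Combining the Two Parts} \label{sec:combine}
%-----------------------------------------------------------------------

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
We store the two hierarchies. The first has size $O(tL)$, and by Lemma~\ref{lem:heavy-size} the second has size $O(L^{3/2}/(h\,\eps^{k/2}))$. A query is rounded to $\Gamma$ and passed to the search of Section~\ref{sec:light}. If the search declares it heavy, then it belongs to $H$ by definition, and we apply Lemma~\ref{lem:heavy-query}. In either case a correct answer is found in $O(hL)$ time.

It remains to consider preprocessing. The functions $F$ and $F^*$ are polyhedral, and since $k$ is fixed, their regions of linearity can be computed in time polynomial in $t$. On each region of $F^*$, both $G_{\delta}(x,\cdot)$ and $G_{\delta}(y,\cdot)$ are affine. A condition of the form $\rho_{\delta}(x,y) \leq r$ can thus be tested by solving two linear programs per region, and the same holds for $\rho^*_{\delta}$. Caps and windows are polytopes of polynomial complexity. We find $H$ by running the search on each of the $O(1/\eps^k)$ points of $\Gamma$, and we build all levels greedily. The total time is polynomial in $t$ and $1/\eps$.
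\end{proof}

By Lemma~\ref{lem:reduction}, this also completes the proof of Theorem~\ref{thm:main}.

%=======================================================================
\section{Additional Results} \label{sec:additional}
%=======================================================================

%-----------------------------------------------------------------------
\subsection{Facet-Sensitive Membership Queries} \label{sec:membership}
%-----------------------------------------------------------------------

An \emph{$\eps$-approximate membership query} for a convex body $K$ must accept a point $q$ if $q \in K$, and must reject it if its distance from $K$ exceeds $\eps \cdot \diam(K)$. It was shown in~\cite{AFM17a} that such queries can be answered in $O(\log(1/\eps))$ time with $O(1/\eps^{(d-1)/2})$ storage. That storage is optimal in the worst case, but it takes no advantage of a body having few facets.

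\begin{thm} \label{thm:membership}
Let $K$ be a $d$-dimensional polytope with $t$ facets, where $d \geq 2$. Let $0 < \eps \leq 1/2$, $L = \log_2(1/\eps)$, and $h \geq 1$. Then $\eps$-approximate membership queries for $K$ can be answered in $O(hL)$ time with storage $O(tL + L^{3/2}/(h\,\eps^{(d-1)/2}))$.
\end{thm}

\begin{proof}
By John's theorem, after an affine transformation we may assume that $B \subseteq K \subseteq dB$. Then $K = \{q \ST \gamma(q) \leq 1\}$, where $\gamma(q) = \max_i \inner{a_i}{q}$, each $\|a_i\| \leq 1$, and $\gamma(q) \geq \|q\|/d$. On each of the $2d$ facets of the cube $[-1,1]^d$, the function $\gamma$ is a maximum of $t$ affine functions of $d-1$ variables, and it is at least $1/d$. After rescaling by a constant, we apply Theorem~\ref{thm:eval} to each of these restrictions, with an error that is a sufficiently small constant multiple of $\eps$.

Since $\gamma$ is positively homogeneous, for any $q \neq 0$ this provides an index $i$ with $\inner{a_i}{q} \geq \gamma(q)/(1+\eps)$. We accept $q$ if $q = 0$ or $\inner{a_i}{q} \leq 1$. All points of $K$ are accepted, and every accepted point lies in $(1+\eps)K$. In the original coordinates, this is a scaling of $K$ by $1+\eps$ about an interior point, so it lies within distance $\eps \cdot \diam(K)$ of $K$.
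\end{proof}

If $t \leq 1/\eps^{(d-1)/4}$ we may simply scan the facets, and otherwise we may take $h = 1/\eps^{(d-1)/4}$. Up to logarithmic factors, every polytope therefore admits query time $1/\eps^{(d-1)/4}$ with storage proportional to its number of facets.

%-----------------------------------------------------------------------
\subsection{The Exponent in the Overlap Bound} \label{sec:sharp}
%-----------------------------------------------------------------------

Let $k \geq 2$ and $X = B$. For small $\delta$, let $f(x) = \max_u \inner{u}{x}$, where $u$ ranges over a finite set of unit vectors that is dense enough for $f \geq 1 - \delta$ to hold on the unit sphere. A single piece is at least $1 - 2\delta$ only on a spherical cap of radius $O(\sqrt{\delta})$. Any subfamily whose maximum is at least $f - \delta$ therefore has $\Omega(1/\delta^{(k-1)/2})$ members. All of them are within $2\delta$ of $f$ on the ball $\delta B$. Hence, for any exponent $s > 0$,
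\[
    \int_X I(x)^s \, dx ~ = ~ \Omega\big( \delta^{\,k - s(k-1)/2} \big).
\]
This is unbounded as $\delta \to 0$ whenever $s > 2k/(k-1)$. So for each $s > 2$, the analogue of Theorem~\ref{thm:overlap} with exponent $s$ fails in all sufficiently high dimensions.

%=======================================================================
\section{Concluding Remarks} \label{sec:conc}
%=======================================================================

We have shown that the caps of a suitably chosen approximation overlap by only a constant amount in mean square. Together with an area-sensitive packing bound, this reduces the $\eps$-dependent cost of approximate nearest-neighbor queries to its square root at every storage level, up to polylogarithmic factors.

We have not proved a matching lower bound. Although the exponent in Theorem~\ref{thm:overlap} cannot be raised, the example that shows this has all of its heavy queries near a single point, where they are easy to handle by other means. It is open whether exploiting such structure leads to an exponent below $d/4$ with near-linear storage.

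Our preprocessing is polynomial, but it takes far more time than the size of the structure. If it could be done in time nearly proportional to that size, then choosing $m = 1/\eps^{d/6}$ would give approximate bichromatic closest pairs at a cost of roughly $1/\eps^{d/6}$ per point, compared with roughly $1/\eps^{d/4}$ in~\cite{AFM17b,Cha18}. It would also be interesting to extend the tradeoff to non-Euclidean distance functions.

\end{document}
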